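# The effective viscosity of a dilute suspension to all orders, without separation, stationarity or mixing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gérard-Varet and Mecherbet justified the second-order correction to Einstein's formula for well-separated deterministic suspensions, with an error $O(\lambda^{7/3})$ in the volume fraction $\lambda$. We replace separation by upper bounds on the number of close tuples of particles. The particles may touch, and no stationarity or decay of correlations is assumed. We expand the effective viscosity to every order $k$ with error $O(\lambda^{k+1}|\log\lambda|^k)$, and show that this error is optimal for every $k$. This yields the Batchelor–Green formula for the equilibrium hard-sphere gas. For well-separated particles we obtain a convergent series in $\lambda^{1/3}$ and improve the exponent $7/3$ to the optimal $8/3$.

## 1. Introduction

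### 1.1 Setting

A *packing of radius $r$* is a finite set $X\subset\mathbb R^3$ with mutual distances at least $2r$. For $F\subset X$ put $B_F=\bigcup_{x\in F}B(x,r)$. Let $\mathbb S$ be the space of trace-free symmetric matrices, $D$ the symmetric gradient, and $V$ the space of divergence-free fields in $\dot H^1\cap L^6(\mathbb R^3)$.

Let $X_n$ be packings of $n$ points and radius $r_n$ in a fixed compact set, where $n$ runs through any sequence tending to infinity. We always assume
$$\tfrac{4\pi}3nr_n^3\to\lambda>0,\qquad \rho_n:=\tfrac1n\sum_{x\in X_n}\delta_x\rightharpoonup\rho\in L^\infty. \tag{A0}$$
Given $g_n\to g$ in $L^{6/5}$, the velocity $u_n\in V$ is defined by $Du_n=0$ on $B_{X_n}$ and
$$2\mu\int Du_n:Dv=\int g_n\cdot v\qquad\text{for all }v\in V\text{ with }Dv=0\text{ on }B_{X_n}.$$
This is the weak form of the fluid–particle system of [GM].

### 1.2 Known results

**Deterministic configurations.** Following [GH], Gérard-Varet and Mecherbet [GM] assume
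$$|x-y|\ge cn^{-1/3}\quad\text{for } x\ne y\in X_n, \tag{A1}$$
$$\mu_{2,n}:=\tfrac{75\mu}{16\pi}\mathcal M(x-y)\big(1_{x\ne y}\,\rho_n\otimes\rho_n-\rho\otimes\rho\big)\to\mu_2(x)\delta_{x=y}\quad\text{in }\mathcal D'. \tag{A2}$$
Here $\mu_2\in L^\infty$ and $\mathcal MS=-D\big((Sx\cdot x)x/|x|^5\big)$, the derivative being distributional. They prove that every accumulation point $u_\lambda$ of $u_n$ solves
$$-\operatorname{div}\big(2[\mu+\tfrac52\mu\rho\lambda+\mu_2\lambda^2]Du_\lambda\big)+\nabla p=g+R_\lambda, \tag{1.1}$$
with $|\langle R_\lambda,\phi\rangle|\le C\lambda^{7/3}\|D\phi\|_{L^q}$ for $q\ge3$, provided $g\in L^{3+\varepsilon}$.

**Stationary ergodic configurations.** Suppose there is a uniform gap between the particles. Gérard-Varet [G] proves the Batchelor–Green formula [BG] with error $O(\lambda^{5/2})$, under decorrelation conditions on the first five correlation functions. Duerinckx and Gloria [DG1] prove the cluster expansion to all orders under quantitative mixing; see also [DG2, Theorem 3]. When the $j$-point intensities are $O(\lambda^j)$, their error at order $k$ is $O(\lambda^{k+1}|\log\lambda|^k)$. They show that the logarithm is needed for $k=1$. Mixing is not needed for dilution by random deletion or by dilation of a fixed stationary process.

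Without a gap, homogenization [DG3] and the first-order formula [DG1] are known in the stationary setting. To my knowledge, no higher-order result allows contacts, and none treats non-stationary configurations without (A1).

### 1.3 New results

The *$s$-clusters* of a packing are the connected components of the graph joining points at distance at most $sr$. We call the $4$-clusters *aggregates*, and write $N_x$ for the cardinality of the aggregate of $x$.

Let $\mathcal T$ be a tree on $\{1,\dots,j\}$ with edge lengths $s=(s_e)$. Let $\mathsf n_{\mathcal T,s}(X)$ be the number of $j$-tuples of distinct points of $X$ with $|x_a-x_b|\le s_{ab}r$ for every edge $ab$. We assume that for some $K$, all balls $U$ and all $(\mathcal T,s)$,
$$\limsup_n\tfrac1n\,\mathsf n_{\mathcal T,s}(X_n\cap U)\le K|U|\prod_e(K\lambda s_e^3), \tag{H1}$$
$$\limsup_n\tfrac1n\sum_{x\in X_n\cap U}N_x^{16}\le K|U|. \tag{H2}$$
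Thus close tuples are, up to constants, no more frequent than for independent points, and large aggregates are rare. For small $\lambda$, both conditions follow from (A1) with $K=7c^{-3}$, by counting disjoint balls. Corollary 3 gives random examples.

For a packing $F$, define symmetric operators on $\mathbb S$ by
$$E(F)S:S=\min\Big\{\int|Dv|^2:\ v\in V,\ Dv=S\text{ on }B_F\Big\},$$
$$\delta E(F)=\sum_{H\subset F}(-1)^{|F\setminus H|}E(H),\qquad E^{(j)}(X)=\sum_{F\subset X,\ |F|=j}\delta E(F).$$
So $E^{(j)}$ involves only Stokes problems with at most $j$ spheres.

**Theorem 1.** *Assume (A0), (H1), (H2) and put $\theta=K\lambda$. Every subsequence has a further subsequence along which (a)–(c) hold.*

*(a) There is a symmetric tensor field $A$, with $0\le A\le C\theta$, such that for all $g_n\to g$ in $L^{6/5}$, $u_n$ converges weakly in $V$ to the solution of*
$$-\operatorname{div}\big(2\mu(I+A)Du\big)+\nabla p=g,\qquad\operatorname{div}u=0.$$

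*(b) For all $j\ge1$ and a.e. $x$, the following limit exists:*
$$b_j(x)=\lim_{\eta\to0}\lim_n\frac{E^{(j)}(X_n\cap B(x,\eta))}{|B(x,\eta)|}.$$

*(c) Put $A_j=\sum_{p=1}^j(\frac25)^{p-1}\sum_{j_1+\dots+j_p=j}b_{j_1}\cdots b_{j_p}$, so that $A_1=\frac52\rho\lambda$ and $A_2=b_2+\frac52\rho^2\lambda^2$. For every $k\geq1$ there are $\theta_k,C_k>0$, depending only on $k$, such that for $\theta\le\theta_k$,*
$$\|A_k\|_\infty\le C_k\theta^k|\log\theta|^{k-1},\qquad\Big\|A-\sum_{j=1}^kA_j\Big\|_\infty\le C_k\theta^{k+1}|\log\theta|^k.$$

*(d) The error bound is optimal. For every $k$ there are $K,c_k>0$ such that, for all small $\lambda$, some sequence satisfying the hypotheses has $|A-\sum_{j\le k}A_j|\ge c_k\lambda^{k+1}|\log\lambda|^k$ on a set of volume $1/2$.*

**Theorem 2.** *Assume (A0) and (A1), with centres independent of $\lambda$ and $\frac{4\pi}3nr_n^3=\lambda$. There is $\lambda_0=\lambda_0(c)>0$ with the following properties.*

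*(a) Every subsequence has a further subsequence along which (A2) holds for some $\mu_2\in L^\infty$, and Theorem 1(a) holds for all $\lambda\le\lambda_0$ simultaneously, with*
$$A=\tfrac52\rho\lambda+\frac{\mu_2}\mu\lambda^2+\sum_{m\ge8}a_m\lambda^{m/3},\qquad\|a_m\|_\infty\le C(2\lambda_0)^{-m/3}.$$
*The field $a_8$ is the weak limit of $\frac{15}{16\pi}(\frac3{4\pi})^{2/3}n^{-8/3}\sum_{x\ne y\in X_n}\Delta\mathcal M(x-y)\,\delta_x$.*

*(b) If (A2) holds and $\lambda\le\lambda_0$, then in (1.1)*
$$|\langle R_\lambda,\phi\rangle|\le C\lambda^{8/3}\|g\|_{L^{6/5}}\|D\phi\|_{L^q}\qquad\text{for all }q\ge2.$$
*For $1<q<2$ and $\lambda\le\lambda_0(c,q)$, the same holds with $\|g\|_{L^{6/5}\cap L^3}$.*

*(c) The exponent $8/3$ cannot be improved.*

A term $\lambda^{8/3}$ is familiar for cubic lattices [NK]. For conductivity in dilated stationary media, analyticity in the dilation parameter is due to Pertinand [P]. Theorem 2 requires neither periodicity nor stationarity.

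**Corollary 3.** *Let $\mathcal P$ be a stationary ergodic process of centres of disjoint open unit balls, with volume fraction $\lambda$ and $j$-point densities $f_j\le(K_0\lambda)^j$ for all $j$. Let $\mathcal O$ be a bounded Lipschitz domain of volume $1$. If $K_0\lambda$ is small, then almost surely the packings $r\mathcal P\cap\mathcal O$, $r\to0$, satisfy (A0), (H1), (H2) with $\rho=1_{\mathcal O}$ and $K=CK_0$.*

*If moreover $f_2(0,y)=(\frac{3\lambda}{4\pi})^2g_2(|y|)$, then every limit $A$ satisfies, a.e. in $\mathcal O$,*
$$A=\tfrac52\lambda+\Big(\frac52+\frac9{160\pi^2}\int_{|y|\ge2}\operatorname{tr}\delta E(\{0,y\})\,g_2(|y|)\,dy\Big)\lambda^2+O_{K_0}(\lambda^3|\log\lambda|^2).$$

This is the Batchelor–Green formula, with an absolutely convergent integral. It applies to the equilibrium hard-sphere gas at small activity, which is ergodic and isotropic, satisfies the density bounds, and has $g_2=1+O(\lambda)$ on $(2,\infty)$ [R, Chapter 4]. That gas has no uniform gap, so the second-order results of [G, DG1] do not cover it.

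We treat only equal spheres in $\mathbb R^3$. The memoir [DG1] also covers other shapes and dimensions, and $j$-point intensities much larger than $\lambda^j$.

**Method.** We compare $E$ with $\sum_{j\le k}E^{(j)}$ for an arbitrary finite packing (Proposition 4.1). After deleting the rare large clusters, we apply the method of reflections to whole clusters. Distant interactions are bounded in $L^p$, with high moments of local particle counts taking the place of mixing.

Several ingredients are borrowed. These are reflections as orthogonal projections [HV], discrete Calderón–Zygmund bounds [GH], random deletion [DG4, DG1], moment conditions on aggregates [DG3], oscillating test functions [MT], and the classical use of a spherical sample in cluster expansions (see [FFC]).

## 2. Preliminaries

In Sections 2–4 we take $r=1$. Energies scale like $r^3$.

### 2.1 Projections

Write $L^2=L^2(\mathbb R^3;\mathbb S)$ and $\mathcal H=DV\subset L^2$. The orthogonal projection $\Gamma$ onto $\mathcal H$ is the Fourier multiplier with
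$$\hat\Gamma(\xi)S:S=2|S\xi|^2/|\xi|^2-2(S\xi\cdot\xi)^2/|\xi|^4.$$
It is bounded on $L^p$ for $1<p<\infty$, and $\Gamma=-\frac{4\pi}3\mathcal M\star=\frac25I+\mathrm{p.v.}\,\mathcal K\star$. Off the origin, $\mathcal K=-\frac3{4\pi}\mathcal M$ is even, homogeneous of degree $-3$, biharmonic and trace-free, with zero spherical means. For every ball $U$,
$$\Gamma(1_US)=\tfrac25S\quad\text{on }U. \tag{2.1}$$
Indeed, the principal value at $x\in U$ equals $\int_{S^2}\mathcal K(\omega)S\log\varrho(\omega)\,d\omega$, where $\varrho(\omega)$ is the distance from $x$ to $\partial U$ in direction $\omega$. It vanishes because $\varrho(\omega)\varrho(-\omega)$ is constant.

Let $W_F=\{e\in\mathcal H:e=0\text{ on }B_F\}$, and let $Q_F$ be the orthogonal projection of $L^2$ onto $\mathcal H\ominus W_F$. Let $e^S\in\mathcal H\cap C_c^\infty$ be linear in $S$ and equal to $S$ on a ball containing all the sets under consideration. Then
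$$E(F)S:S=\langle e^S,Q_Fe^S\rangle,\qquad Q_{\{x\}}e^S=\tfrac52\Gamma(1_{B(x,1)}S),\qquad E(\{x\})=\tfrac{10\pi}3I, \tag{2.2}$$
the last two identities by (2.1).

For a grid of cubes $\square$ of side $\ell$, put $\|f\|_{p,a}=(\sum_\square\|f\|_{L^a(\square)}^p)^{1/p}$.

**Lemma 2.1.** *Let $\kappa(x,y)$ be a kernel with $|\kappa|\le M\ell^{-3}$, equal to $\mathcal K(x-y)$ for $|x-y|>M\ell$. Then $\|\kappa f\|_{p,\infty}\le C_{p,M}\ell^{-3}\|f\|_{p,1}$ for $1<p<\infty$. The same holds for measures $f$.*

*Proof.* By scaling, let $\ell=1$. The matrix $\gamma_{\square\square'}=\int_\square\Gamma1_{\square'}$ is bounded on $\ell^p$ because $\Gamma$ is bounded on $L^p$. For $x\in\square$ and $y\in\square'$ we have $|\kappa(x,y)-\gamma_{\square\square'}|\le C(1+\operatorname{dist}(\square,\square'))^{-4}$. Young's inequality bounds the contribution of this difference. ∎

### 2.2 A lifting that allows contacts

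For an aggregate $\alpha$, choose $x_\alpha\in\alpha$ and put $\mathcal B_\alpha=B(x_\alpha,4|\alpha|)$. The sets $U_\alpha=\bigcup_{x\in\alpha}B(x,2)\subset\mathcal B_\alpha$ are pairwise disjoint.

**Lemma 2.2.** *There are linear maps $\mathcal L_\alpha:L^2\to\mathcal H$ such that $\mathcal L_\alpha h$ is supported in $U_\alpha$, has zero mean, equals $h$ on $B_\alpha$ if $h\in\mathcal H$, and satisfies $\|\mathcal L_\alpha h\|\le C|\alpha|^2\|h\|_{L^2(\mathcal B_\alpha)}$.*

*For a packing $F$, put $\mathcal L_F=\sum\mathcal L_\alpha$ and $\nu_F=\sum|\alpha|^41_{\mathcal B_\alpha}$, summing over its aggregates. Then $\|\mathcal L_Fh\|^2\le C\int\nu_F|h|^2$, and on any grid with $\ell\ge1$,*
$$\int\nu_F\le C\sum_{x\in F}N_x^6,\qquad\|\nu_F\|_\infty\le C\max_x N_x^7,\qquad\|\nu_F\|_{2,\infty}^2\le C\sum_{x\in F}N_x^{15}. \tag{2.3}$$

*Proof.* On the unit ball, the strains of divergence-free $H^1$ fields form a closed subspace of $L^2$, by Korn's inequality. Such fields have vector potentials in $H^2$, depending on them linearly and continuously [CM]. Projecting onto this subspace and rescaling gives a linear map $h\mapsto\psi$ with
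$$\|\nabla^a\psi\|_{L^2(\mathcal B_\alpha)}\le C|\alpha|^{2-a}\|h\|_{L^2(\mathcal B_\alpha)}\qquad(a=0,1,2),$$
and $D\operatorname{curl}\psi=h$ on $\mathcal B_\alpha$ if $h\in\mathcal H$. Take $\chi\in C_c^\infty(U_\alpha)$ equal to $1$ on $B_\alpha$, with $\|\chi\|_{C^2}\le C$, and set $\mathcal L_\alpha h=D\operatorname{curl}(\chi\psi)$.

The bound on $\mathcal L_F$ follows from the disjoint supports. The first bound in (2.3) is immediate. At most $CN^3$ balls $\mathcal B_\alpha$ with $|\alpha|\le N$ meet a given unit cube, which gives the second. For the third we may take $\ell=1$. The part $\nu^N$ of $\nu_F$ with $|\alpha|=N$ satisfies $\nu^N\le CN^7$ and $\|\nu^N\|_{1,\infty}\le CN^6|\{x:N_x=N\}|$. Now use $\nu_F^2\le C\sum_NN^2(\nu^N)^2$. ∎

### 2.3 Tree decay

Fix $J\ge1$. Here and in Lemma 3.1, constants may depend on $J$. Put
$$\delta Q_F=\sum_{H\subset F}(-1)^{|F\setminus H|}Q_H,\qquad\Omega_F=\bigcup_{x\in F}B(x,4J),\qquad w(F)=\max_{\mathcal T}\prod_{xy\in\mathcal T}|x-y|^{-3},$$
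where $\mathcal T$ runs over the spanning trees of $F$. Each factor is at most $1$, so the product over the edges of any connected multigraph on $F$ is at most $w(F)$.

**Lemma 2.3.** *For $1\le|F|\le J$ we have $\delta Q_F=\Gamma\tau_F\Gamma$, with $\tau_F=1_{\Omega_F}\tau_F1_{\Omega_F}$ self-adjoint and $\|\tau_F\|\le Cw(F)$. If $0\in F$, $|F|<J$ and $|y|\ge C(1+\operatorname{diam}F)$, then*
$$\delta E(F\cup\{y\})=-\tfrac{10\pi}3\big(\delta E(F)\mathcal K(y)+\mathcal K(y)\delta E(F)\big)+O\big((1+\operatorname{diam}F)|y|^{-4}\big). \tag{2.4}$$

*Proof.* We have $Q_F\mathcal L_F\Gamma=Q_F$ and $\delta Q_F=Q_F\,\delta Q_F\,Q_F$. So we may set $\tau_F=\mathcal L_F^*\,\delta Q_F\,\mathcal L_F$, and it suffices to prove $\|\delta Q_F\|\le Cw(F)$. Similarly $Q_F=\Gamma(\mathcal L_F^*Q_F\mathcal L_F)\Gamma$, with a bounded middle factor localized in $\Omega_F$. The decay of $\mathcal K$ therefore gives
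$$\|Q_{F_1}Q_{F_2}\|\le C\operatorname{dist}(F_1,F_2)^{-3}$$
for disjoint sets of at most $J$ points.

We use induction on $|F|$, the case $|F|=1$ being clear. Choose a partition $F=F_1\sqcup F_2$ into nonempty sets that maximizes $d=\operatorname{dist}(F_1,F_2)$. Then $F$ is a single $d$-cluster, so $\operatorname{diam}F\le Jd$ and $w(F)\ge d^{-3J}$. The claim is trivial for bounded $d$.

For large $d$ and $G_i\subset F_i$,
$$Q_{G_1\cup G_2}=\sum_{m\ge1}(-1)^{m-1}\big(Q_{G_1}Q_{G_2}Q_{G_1}\cdots+Q_{G_2}Q_{G_1}Q_{G_2}\cdots\big),$$
with $m$ factors in each product. Indeed, the sum $\Sigma$ converges, has range in that of $Q_{G_1\cup G_2}$, and satisfies $Q_{G_i}\Sigma=Q_{G_i}$. Inserting $Q_G=\sum_{\emptyset\ne H\subset G}\delta Q_H$ and using inclusion–exclusion gives
$$\delta Q_F=\sum_{m\ge2}(-1)^{m-1}\sum\delta Q_{H_1}\cdots\delta Q_{H_m}. \tag{2.5}$$
Here the nonempty sets $H_a$ lie alternately in $F_1$ and $F_2$ and have union $F$.

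There are at most $C^m$ terms of length $m$. By induction, each is bounded by $C^md^{-3(m-1)}\prod_a w(H_a)$. For $m\le J$ this is at most $Cw(F)$, since consecutive sets can be joined by edges of length at most $Jd$. The terms with $m>J$ sum to at most $Cd^{-3J}\le Cw(F)$.

For (2.4), apply (2.5) to the partition $F\sqcup\{y\}$. This gives
$$\delta Q_{F\cup\{y\}}=-\delta Q_FQ_{\{y\}}-Q_{\{y\}}\delta Q_F+O(|y|^{-6}).$$
By (2.2), $Q_{\{y\}}e^S=\frac{10\pi}3\mathcal K(y)S+O((1+\operatorname{diam}F)|y|^{-4}|S|)$ on $\Omega_F$. ∎

**Lemma 2.4.** *If $\Phi(Y)=\sum_{F\subset Y,\,|F|\le d}c_F$ for all subsets $Y$ of a finite set, then $\sum_j|\sum_{|F|=j}c_F|\le(4e)^d\max_Y|\Phi(Y)|$.*

*Proof.* Keep each point independently with probability $t$. The expectation of $\Phi$ is the polynomial $\sum_jt^j\sum_{|F|=j}c_F$, which is therefore bounded by $\max|\Phi|$ on $[0,1]$. Lagrange interpolation at the nodes $i/d$ bounds the sum of its absolute coefficients by $\max|\Phi|\sum_i\frac{(2d)^d}{i!(d-i)!}\le(4e)^d\max|\Phi|$. ∎

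## 3. Reflections between clusters

Fix $S$ with $|S|=1$. In Sections 3 and 4 we write $E$ for $ES:S$, and likewise for $E^{(j)}$. Since the operators are symmetric, it suffices to estimate these scalars.

Call a packing $G$ *$(J,\ell)$-separated* if each of its $\ell$-clusters $\gamma$ has at most $J$ points. Let $\ell\ge16J$. The sets $\Omega_\gamma$ then have diameter at most $J\ell$ and mutual distances at least $\ell/2$.

Let $\Gamma'$ have kernel $\mathcal K(x-y)$ when $|x-y|\ge\ell/2$ and $x,y$ do not lie in a common $\Omega_\gamma$, and kernel zero otherwise. For $Y\subset G$ put
$$T_Y=\sum_\gamma\ \sum_{\emptyset\ne H\subset\gamma\cap Y}\tau_H,\qquad P_m(Y)=\langle S,T_Y(\Gamma'T_Y)^{m-1}S\rangle,$$
where $S$ stands for $S1_{\Omega_G}$. Expanding gives a sum over sequences $(H_1,\dots,H_m)$. Let $P_{m,j}(Y)$ be the part with $|H_1\cup\dots\cup H_m|=j$. It vanishes for $j>Jm$.

**Lemma 3.1.** *There is $\ell_J$ such that for $\ell\ge\ell_J$ and $Y,Y'\subset G$,*
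$$E(Y)=\sum_{m\ge1}(-1)^{m-1}P_m(Y),\qquad E^{(j)}(Y)=\sum_{m\ge1}(-1)^{m-1}P_{m,j}(Y), \tag{3.1}$$
$$\sum_j|P_{m,j}(Y)-P_{m,j}(Y')|\le C(C\ell^{-3})^{m-1}|G|^{1/2}|Y\triangle Y'|^{1/2}, \tag{3.2}$$
$$\sum_j|E^{(j)}(Y)-E^{(j)}(Y')|\le C|G|^{1/2}|Y\triangle Y'|^{1/2}. \tag{3.3}$$
*Moreover, $\|Q_Ge^S\|_{4,2}\le C|G|^{1/4}$ on the grid of side $\ell$.*

*Proof.* Each cube meets boundedly many sets $\Omega_\gamma$, and conversely. Also $|\Omega_\gamma|\le C$. Hence
$$\|T_Yh\|_{4,1}+\|T_Yh\|_{4,2}\le C\|h\|_{4,\infty}.$$
Lemma 2.1 gives $\|(\Gamma'T_Y)^aS\|_{4,\infty}\le C(C\ell^{-3})^a|G|^{1/4}$. For large $\ell$, the series
$$\phi=\sum_{m\ge1}(-1)^{m-1}T_Y(\Gamma'T_Y)^{m-1}S$$
thus converges, solves $\phi=T_Y(S-\Gamma'\phi)$, and has $\|\phi\|_{4,1}+\|\phi\|_{4,2}\le C|G|^{1/4}$.

With $\phi_\gamma=1_{\Omega_\gamma}\phi$, the equation implies
$$\Gamma\phi_\gamma=Q_{\gamma\cap Y}\Big(e^S-\sum_{\gamma'\ne\gamma}\Gamma\phi_{\gamma'}\Big).$$
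So $\Gamma\phi$ lies in the range of $Q_Y$, and $e^S-\Gamma\phi\in W_Y$. Therefore $Q_Ye^S=\Gamma\phi$. This proves the first identity in (3.1), and the second follows by inclusion–exclusion.

To bound $\Gamma\phi$ on $\square$, use $L^2$ boundedness for $\Gamma(1_{3\square}\phi)$ and Lemma 2.1 for the rest. This proves the last assertion of the lemma.

Next,
$$P_m(Y)-P_m(Y')=\sum_{a=0}^{m-1}\big\langle(\Gamma'T_Y)^aS,\ (T_Y-T_{Y'})(\Gamma'T_{Y'})^{m-1-a}S\big\rangle.$$
At most $|Y\triangle Y'|$ clusters contribute to $T_Y-T_{Y'}$. By Hölder's inequality,
$$|\langle f,(T_Y-T_{Y'})h\rangle|\le C|Y\triangle Y'|^{1/2}\|f\|_{4,\infty}\|h\|_{4,\infty}.$$
Thus $|P_m(Y)-P_m(Y')|$ is bounded by the right side of (3.2). Lemma 2.4, applied to $\omega\mapsto P_m(\omega\cap Y)-P_m(\omega\cap Y')$ with $d=Jm$, gives (3.2) with a larger $C$. Summing over $m$ gives (3.3). ∎

A colouring argument reduces the $j$-body terms of any packing to the separated case.

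**Lemma 3.2.** *For each $k$ there is a finite family of integers $(c_{\mathcal I})$ with the following property. Every packing $X$ has $(k,\ell_k)$-separated subsets $X^{\mathcal I}$ such that*
$$E^{(j)}(Y)=\sum_{\mathcal I}c_{\mathcal I}E^{(j)}(Y\cap X^{\mathcal I})\qquad(Y\subset X,\ j\le k).$$
*In particular, $|E^{(j)}(X)-E^{(j)}(X\setminus Z)|\le C_k|X|^{1/2}|Z|^{1/2}$ for $Z\subset X$ and $j\le k$.*

*Proof.* The graph joining points at distance at most $k\ell_k$ has bounded degree. Colour it properly with a number of colours depending only on $k$. For a set $\mathcal I$ of at most $k$ colours, let $X^{\mathcal I}$ be the set of points with colour in $\mathcal I$. An $\ell_k$-connected set of $k+1$ points has $k+1$ different colours, so $X^{\mathcal I}$ is $(k,\ell_k)$-separated.

The part of $E^{(j)}(Y)$ coming from sets with exactly the colours $\mathcal I'$ is $\sum_{\mathcal I\subset\mathcal I'}(-1)^{|\mathcal I'\setminus\mathcal I|}E^{(j)}(Y\cap X^{\mathcal I})$. Sum over $|\mathcal I'|\le k$. The last claim follows from (3.3). ∎

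## 4. The cluster expansion for a finite packing

**Proposition 4.1.** *For each $k\ge1$ there are $\theta_k,C_k>0$ with the following property. Let $0<\theta\le\theta_k$, and let a packing $X$ and a number $\mathcal N$ satisfy*
$$\sum_{x\in X}N_x^{16}\le\mathcal N,\qquad\mathsf n_{\mathcal T,s}(X)\le\mathcal N\prod_e(\theta s_e^3) \tag{4.1}$$
*for all trees with at most $256k^3$ vertices and all lengths $s_e\in\{2,4,8,\dots\}$ not exceeding $\theta^{-k}$. Then*
$$|E^{(j)}(X)|\le C_k\mathcal N(\theta|\log\theta|)^{j-1}\quad(j\le k),\qquad\Big|E(X)-\sum_{j\le k}E^{(j)}(X)\Big|\le C_k\mathcal N(\theta|\log\theta|)^k.$$

*Proof.* Constants depend only on $k$. Let $J=64k$, let $\ell$ be the power of $2$ in $[\theta^{-1/6},2\theta^{-1/6})$, and put
$$R=\theta^{-(k+1)/3},\qquad\varepsilon_j=\theta(\theta|\log\theta|)^{\min(j,k+1)-1}.$$
For small $\theta$ we have $\ell\ge\ell_J$ and $J\ell\le R\ll\theta^{-k}$. Moreover $\varepsilon_j$ is nonincreasing in $j$, $\varepsilon_i\varepsilon_j\le\varepsilon_{i+j}$, and $R^3\varepsilon_j\ge1$.

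*Step 1: deleting large clusters.* Let $Z$ be the union of the $\ell$-clusters with more than $J$ points, and let $G=X\setminus Z$. Each point of $Z$ belongs to an $\ell$-connected set of $J+1$ points. Hence
$$|Z|\le C\mathcal N(\theta\ell^3)^J\le C\mathcal N\theta^{32k}.$$
By Hölder's inequality, $\sum_{x\in Z}N_x^{15}\le\mathcal N^{15/16}|Z|^{1/16}\le C\mathcal N\theta^{2k}$.

The set $Z$ is a union of aggregates of $X$. So $h=\mathcal L_Z(e^S-Q_Ge^S)$ belongs to $W_G$ and is orthogonal to $Q_Ge^S$. Also $Q_Ge^S+h=S$ on $B_X$. Lemmas 2.2 and 3.1 give
$$0\le E(X)-E(G)\le\|h\|^2\le C\int\nu_Z+C\|\nu_Z\|_{2,\infty}\|Q_Ge^S\|_{4,2}^2\le C\mathcal N\theta^k.$$
By Lemma 3.2, $|E^{(j)}(X)-E^{(j)}(G)|\le C\mathcal N\theta^k$ for $j\le k$. It therefore suffices to treat $G$.

By (3.2) with $Y'=\emptyset$,
$$\sum_{m>2k}\sum_j|P_{m,j}(G)|\le C\ell^{-6k}\mathcal N\le C\theta^k\mathcal N.$$
In view of (3.1), it remains to prove
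$$|P_{m,j}(G)|\le C\mathcal N\theta^{-1}\varepsilon_j\qquad(m\le2k,\ j\le2kJ). \tag{4.2}$$

*Step 2: moments of local counts.* From now on the grid has side $R$. Let $\square^*$ be the cube concentric with $\square$ of side $C_1R$, where $C_1=C_1(k)$ is large. Put
$$\mathsf W_j(\square)=\sum_{F\subset X\cap\square^*,\ |F|=j}w(F).$$
We claim that for integers $1\le p\le2k$ and $j\le2kJ$,
$$\sum_\square\mathsf W_j(\square)^p\le C\frac{\mathcal N}{\theta R^3}(R^3\varepsilon_j)^p. \tag{4.3}$$

Expand the power as a sum over $(F_1,\dots,F_p)$. Merge overlapping sets to obtain disjoint sets $F_1',\dots,F_{p'}'$, with $p'\le p$ and sizes $j_a'\ge j$. Then $\prod w(F_a)\le\prod w(F_a')$. Each merged family arises from boundedly many tuples and cubes.

Choose a maximizing tree in each $F_a'$, and join these trees by $p'-1$ edges of length at most $CR$. The resulting tree has at most $4k^2J=256k^3$ vertices. Split the lengths of the internal edges dyadically and apply (4.1). Each internal edge contributes a factor at most
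$$C\sum_{s\le CR\text{ dyadic}}s^{-3}\,\theta s^3\le C\theta|\log\theta|,$$
and each joining edge a factor at most $C\theta R^3$. For given sizes, the total is at most
$$C\mathcal N(\theta R^3)^{p'-1}\prod_a(\theta|\log\theta|)^{j_a'-1}\le C\frac{\mathcal N}{\theta R^3}(R^3\varepsilon_j)^{p'}.$$
Since $R^3\varepsilon_j\ge1$, this proves (4.3).

*Step 3: near and far interactions.* Write $\Gamma'=\Gamma_{\rm near}+\Gamma_{\rm far}$, where $\Gamma_{\rm far}$ has kernel $\mathcal K(x-y)1_{|x-y|>R}$.

Consider a chain $\tau_{H_1}\Gamma_{\rm near}\tau_{H_2}\cdots\Gamma_{\rm near}\tau_{H_i}$ with $i\le2k$ and union $F=\bigcup H_a$. It vanishes unless consecutive sets lie in different clusters and $\operatorname{diam}F\le CR$. It is localized in $\Omega_F$. By Lemma 2.3, its norm from $L^\infty$ to $L^1$ is at most
$$C\prod_a w(H_a)\prod_a\operatorname{dist}(H_a,H_{a+1})^{-3}\le Cw(F).$$

Expand $P_m(Y)$, cut at the factors $\Gamma_{\rm far}$, and sort the chains by the size of their union. Then $P_m(Y)$ is a sum of boundedly many expressions
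$$\Phi(Y)=\langle S,\Theta_1(Y)\Gamma_{\rm far}\Theta_2(Y)\cdots\Gamma_{\rm far}\Theta_p(Y)S\rangle,\qquad p\le m.$$
Here $\Theta_a(Y)$ is the sum of the chains of a given length whose union is a subset of $Y$ of a given size $j_a$. Each union comes from boundedly many chains. So, uniformly in $Y\subset G$,
$$\|\Theta_a(Y)h\|_{L^1(\square)}\le C\,\mathsf W_{j_a}(\square)\,\|h\|_{L^\infty(\square^*)}.$$
Apply Hölder's inequality and Lemma 2.1 alternately, the latter with exponents $p,p/2,\dots,p/(p-1)$. With (4.3), we obtain
$$|\Phi(Y)|\le CR^{-3(p-1)}\prod_{a=1}^p\|\mathsf W_{j_a}\|_{\ell^p}\le C\mathcal N\theta^{-1}\prod_a\varepsilon_{j_a}\le C\mathcal N\theta^{-1}\varepsilon_d,\qquad d=\sum_aj_a.$$
Every term of $\Phi$ involves at most $d$ particles. By Lemma 2.4, its contribution to $P_{m,j}(G)$ obeys the same bound, and it vanishes unless $j\le d$. In that case $\varepsilon_d\le\varepsilon_j$. This proves (4.2). ∎

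## 5. The effective equation

We return to radius $r_n$ and rescale Lemma 2.2 accordingly.

**Proposition 5.1.** *Let $X_n$ be packings of radius $r_n$ in a fixed compact set, with at most $n$ points, satisfying (H2) and $\frac{4\pi}3nr_n^3\to\lambda$. Along a subsequence, Theorem 1(a) holds and $E_\infty(U)=\lim_nE(X_n\cap U)$ exists for every ball $U$. For a.e. $x$, as balls $U$ with $x\in\overline U$ shrink to $x$,*
$$E_\infty(U)/|U|\to b(x):=A(x)\big(I+\tfrac25A(x)\big)^{-1}. \tag{5.1}$$

*Proof.* Write $Q_n,W_n,\mathcal L_n$ for the objects attached to $X_n$, and let $\Pi_n=I-Q_n$ on $\mathcal H$. By (H2), $N_*=\max N_x$ satisfies $N_*^{17}\le Cn$. Thus
$$r_nN_*^{9/2}\to0. \tag{5.2}$$
In particular the balls $\mathcal B_\alpha$ shrink uniformly. For $h\in C_c$ and bounded continuous $\varphi\ge0$, Lemma 2.2 and (H2) then give
$$\limsup_n\int\varphi|\mathcal L_nh|^2\le C\theta\int\varphi|h|^2,\qquad\mathcal L_nh\rightharpoonup0. \tag{5.3}$$
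The weak convergence holds because each $\mathcal L_\alpha h$ has zero mean.

*Step 1: limits of strain and stress.* Extract a subsequence with $\Pi_n\to\Pi$ in the weak operator topology. For $e\in\mathcal H\cap C_c$ we have $h_n=e-\mathcal L_ne\in W_n$. By (5.3),
$$\|e\|^2=\lim\langle\Pi_ne,h_n\rangle\le\langle e,\Pi e\rangle^{1/2}(1+C\theta)^{1/2}\|e\|.$$
By density, $\Pi$ is coercive, hence invertible.

For $f\in\mathcal H$ put $e_n=\Pi_nf$ and $\sigma_n=\mathcal L_n^*Q_nf$. Since $Q_n\mathcal L_n\Gamma=Q_n$, we have $e_n+\Gamma\sigma_n=f$. By (2.3), $\nu_{X_n}$ is bounded in $L^2$, so $\mathcal L_n:L^4\to L^2$ is uniformly bounded. Hence $\sigma_n$ is bounded in $L^{4/3}$. It is supported within $o(1)$ of $X_n$.

After a further extraction, $\sigma_n\rightharpoonup\sigma$ for every $f$. By (5.3) and duality, $\sigma\in L^2$. With $e=\Pi f$,
$$e+\Gamma\sigma=f. \tag{5.4}$$

*Step 2: a div–curl identity.* Let $U$ be open and $\varphi\in C_c^\infty(U)$. Let $h_n=Dv_n\rightharpoonup h$ in $\mathcal H$, with $h_n=0$ on $B_{X_n\cap U}$. We claim that
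$$\int\varphi\,e_n:h_n\to\int\varphi\,(e+\sigma):h. \tag{5.5}$$

The field $\zeta_n=e_n+\sigma_n-f=(I-\Gamma)\sigma_n$ is orthogonal to $\mathcal H$. Thus $\operatorname{div}\zeta_n=\nabla p_n$ with $p_n=\Delta^{-1}\operatorname{div}\operatorname{div}\zeta_n$. Both $\zeta_n$ and $p_n$ lie in $L^2$, are bounded in $L^{4/3}$, and have weak limits belonging to $L^2$. We have
$$\int\varphi\,\zeta_n:h_n=-\int(\zeta_n-p_nI):(v_n\otimes\nabla\varphi).$$
Since $v_n$ converges strongly in $L^4_{\rm loc}$, we can pass to the limit and integrate back by parts. The limit is $\int\varphi(e+\sigma-f):h$.

It remains to show that $\int\varphi\,\sigma_n:h_n\to0$. For large $n$, every aggregate whose ball $\mathcal B_\alpha$ meets $\operatorname{supp}\varphi$ lies in $U$. For these aggregates, $\mathcal L_\alpha h_n\in W_n$ is orthogonal to $Q_nf$. Hence
$$\int\varphi\,\sigma_n:h_n=\Big\langle Q_nf,\sum_\alpha\mathcal L_\alpha\big((\varphi-\varphi(x_\alpha))h_n\big)\Big\rangle=O\big(r_nN_*\|\nu_{X_n}\|_\infty^{1/2}\big).$$
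This tends to zero by (2.3) and (5.2).

*Step 3: locality.* Fix a large ball $\mathsf B$ containing a neighbourhood of all particles, with $e^S=S$ on $\mathsf B$. Define $A(x)S$ as the limit stress $\sigma$ for $f=\Pi^{-1}e^S$.

Let $U$ be a ball. The packings $X_n\cap U$ also satisfy (H2). Let $(e',\sigma')$ be any subsequential limit for them as in Step 1, with any datum $f'$. Apply (5.5) to $e_n:e_n'$ in both ways. This gives $\sigma:e'=\sigma':e$ in $U$, that is,
$$AS:e'=\sigma':S\quad\text{in }U\cap\mathsf B.$$
Taking $U=\mathsf B$ shows that $A$ is symmetric. The stresses vanish away from the particles, so in general $\sigma'=1_UAe'$.

Again let $f=\Pi^{-1}e^S$, and put $h_n=e^S-\mathcal L_ne^S$. By (5.5), both $|e_n|^2$ and $e_n:h_n$ converge to $|S|^2+AS:S$ in $\mathcal D'(\mathsf B)$. Lower semicontinuity gives $A\ge0$. The inequality $2e_n:h_n-|e_n|^2\le|h_n|^2$ and (5.3) give $A\le C\theta$.

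Let $u_n^0$ and $u^0$ be the particle-free solutions with forces $g_n$ and $g$. Then $Du_n=\Pi_nDu_n^0\rightharpoonup\Pi Du^0=:Du$. By (5.4), $Du+\Gamma ADu=Du^0$, which is the equation in Theorem 1(a).

*Step 4: small balls.* Put $\Gamma_U=1_U\Gamma1_U$. On $L^2(U)$, the operator $I+\Gamma_UA$ has the inverse
$$I-\Gamma_UA^{1/2}(I+A^{1/2}\Gamma_UA^{1/2})^{-1}A^{1/2},$$
of norm at most $1+\|A\|_\infty$. Apply Step 3 and (5.4) to $X_n\cap U$, with a datum equal to $S$ near $\overline U$. Every subsequential limit of $E(X_n\cap U)S:S$ equals
$$\int_US:A(I+\Gamma_UA)^{-1}S,$$
so $E_\infty(U)$ exists.

Let $x$ be a Lebesgue point of $A$, and let $\bar e=(I+\frac25A(x))^{-1}S$. By (2.1),
$$(I+\Gamma_UA)\bar e-S=\Gamma_U(A-A(x))\bar e.$$
This is $o(|U|^{1/2})$ in $L^2(U)$, and (5.1) follows. ∎

## 6. Proof of Theorem 1(a)–(c)

Part (a) is contained in Proposition 5.1.

*Part (b).* By Lemma 3.2 and a diagonal argument, it suffices to treat $(k,\ell_k)$-separated subsets $G_n\subset X_n$. By (3.3),
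$$\sum_j|E^{(j)}(Y)-E^{(j)}(Y')|\le C\big(|Y\triangle Y'|/n\big)^{1/2}\qquad(Y,Y'\subset G_n). \tag{6.1}$$
Extract so that $E^{(j)}(G_n\cap U)\to\beta_j(U)$ for all $j$ and all rational balls. By (6.1) and (A0), this convergence extends to all balls. Applying (3.3) to $G_n\cap U$ gives $\sum_j|\beta_j(U)|\le C|U|$.

Fix a rational $t\in(0,1)$. Form $G_n^t$ by keeping each point of $G_n$ independently with probability $t$. Then
$$\mathbb E\,E(G_n^t\cap U)=\sum_jt^jE^{(j)}(G_n\cap U)\to\sum_jt^j\beta_j(U).$$

The variable $\Phi=E(G_n^t\cap U)S:S$ concentrates. To see this, let $\mathsf m$ be a median and let $\mathsf d$ be the Hamming distance to the event $\{\Phi\le\mathsf m\}$. The Efron–Stein inequality gives $\operatorname{Var}\mathsf d\le n/2$. Since $\mathbb P(\mathsf d=0)\ge1/2$, we get $\mathbb E\,\mathsf d\le\sqrt n$. By (6.1), $\mathbb E(\Phi-\mathsf m)_+\le Cn^{-1/4}$. The negative part is handled in the same way.

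So there are a further subsequence and a realization for which $E(G_n^t\cap U)\to\sum_jt^j\beta_j(U)$ for all rational balls, hence for all balls. These packings satisfy (H2). By Proposition 5.1, for a.e. $x$,
$$\sum_jt^j\,\frac{\beta_j(B(x,\eta))}{|B(x,\eta)|}\quad\text{converges as }\eta\to0.$$
For a.e. $x$, this holds for all rational $t\in(0,1)$ at once. These power series are uniformly bounded on the unit disc. By Vitali's theorem, each coefficient converges.

*Part (c).* Condition (4.1) consists of finitely many inequalities. For a fixed ball $U$ and large $n$, it therefore holds for the rescaled packing $X_n\cap U$ with $\mathcal N=2K|U|n$. Note that $r_n^3\mathcal N\le C\theta|U|$.

Apply Proposition 4.1, let $n\to\infty$, and shrink $U$. With $\varepsilon_j$ as in Section 4, we get a.e.
$$|b_j|\le C\varepsilon_j\quad(j\le k),\qquad\Big|b-\sum_{j\le k}b_j\Big|\le C\varepsilon_{k+1}.$$
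By (5.1), $A=\sum_{p\ge1}(\frac25)^{p-1}b^p$. Expanding and using $\varepsilon_i\varepsilon_j\le\varepsilon_{i+j}$ proves the estimates. The value of $A_1$ follows from (2.2). ∎

## 7. Proof of Theorem 2

*Step 1: (A2) holds along a subsequence.* Lemma 2.1 with $\ell=cn^{-1/3}$ gives
$$\Big|n^{-2}\sum_{x\ne y}\mathcal M(x-y)f(x)h(y)\Big|\le C\|f\|_{L^2(\rho_n)}\|h\|_{L^2(\rho_n)}. \tag{7.1}$$
Hence, along a subsequence, $\langle\mu_{2,n},f\otimes h\rangle$ converges for all $f,h\in C_c$ to a bilinear form bounded on $L^2\times L^2$.

By (A0), this form vanishes when $f$ and $h$ have disjoint supports. By approximation, it vanishes for all $f,h\in L^2$ with $fh=0$. Its operator thus commutes with multiplication by indicator functions, so the form is $\int\mu_2fh$ with $\mu_2\in L^\infty$. Expanding test functions in Fourier series gives (A2). By (7.1), the convergence also holds for $f=h=1_U$ with $U$ a ball.

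*Step 2: holomorphy.* Put $z=\lambda^{1/3}$, $r=z(3/(4\pi n))^{1/3}$ and $d=cn^{-1/3}$. Use (3.1) with $J=1$, taking for $\tau_{\{x\}}$ the translates of one operator $\tau$. It reads
$$E(X_n\cap U)S:S=r^3\sum_{m\ge1}(-1)^{m-1}\langle S,\tau(\mathsf K_r\tau)^{m-1}S\rangle$$
in $\ell^2(X_n\cap U;L^2(B(0,4)))$. Here $\mathsf K_r$ has kernel $r^3\mathcal K(x-y+r(\xi-\xi'))1_{x\ne y}$, with $\xi,\xi'\in B(0,4)$.

The function $\mathcal K(x+\zeta)$ is holomorphic for complex $|\zeta|\le|x|/5$, where it equals $\mathcal K(x)+O(|\zeta||x|^{-4})$. By Lemma 2.1 and Schur's test, $\|\mathsf K_r\|\le C|r/d|^3$ for complex $|r|\le d/100$. So $E(X_n\cap U)$ extends holomorphically to a disc $|z|<z_0(c)$, where it is bounded by $C|z|^3\rho_n(U)$.

The mean of a biharmonic function $f$ over $B(x,r)$ is $f(x)+\frac{r^2}{10}\Delta f(x)$. Using this twice with (2.2) evaluates the term $m=2$:
$$E(X_n\cap U)=\tfrac52z^3\rho_n(U)+\frac{75z^6}{16\pi n^2}\sum_{x\ne y\in X_n\cap U}\Big(\mathcal M+\frac{r^2}5\Delta\mathcal M\Big)(x-y)+O\big(|z|^9\rho_n(U)\big). \tag{7.2}$$

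*Step 3: passage to the limit.* The measures defining $a_8$ are bounded by $C\rho_n$, so we may assume that they converge. By Montel's theorem, we may also assume that the holomorphic functions (7.2) converge for every ball circumscribed about a dyadic cube.

Divide the limits by $|U|$, and let the cube shrink to $x$. The resulting functions are bounded by $C|z|^3$, since $\|\rho\|_\infty\le C(c)$. By Proposition 5.1, for a.e. $x$ they converge at all small rational $z>0$. By Vitali's theorem they converge to a holomorphic function $b(x,z)$.

For any small $\lambda$, (5.1) now identifies every subsequential limit $A$ as $b(I-\frac25b)^{-1}$ at $z=\lambda^{1/3}$. Hence no extraction depending on $\lambda$ is needed.

By Step 1, the coefficient of $z^6$ in (7.2) converges to
$$\mu^{-1}\int_U\mu_2-\tfrac{25}4\int_U\rho\,\Gamma(\rho1_U).$$
After division by $|U|$, this tends to $\mu_2/\mu-\frac52\rho^2$ at Lebesgue points, by (2.1). In the coefficient of $z^8$, the restriction $y\in U$ is immaterial in the limit, because $|\Delta\mathcal M(x)|\le C|x|^{-5}$. Thus
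$$b=\tfrac52\rho z^3+\big(\mu_2/\mu-\tfrac52\rho^2\big)z^6+a_8z^8+O(z^9).$$
Since $A=b+\frac25b^2+O(z^9)$, Cauchy's estimates give (a).

*Step 4: the remainder.* Apply (a) to a subsequence converging to $u_\lambda$. Then
$$\langle R_\lambda,\phi\rangle=-2\mu\int\Big(\sum_{m\ge8}a_m\lambda^{m/3}\Big)Du_\lambda:D\phi. \tag{7.3}$$
The coefficients are supported in a fixed compact set, and $\mu\|Du_\lambda\|_{L^2}\le C\|g\|_{L^{6/5}}$. This proves (b) for $q\ge2$.

For $1<q<2$, the Hardy–Littlewood–Sobolev inequality gives $\mu\|Du^0\|_{L^{q'}}\le C\|g\|_{L^{6/5}\cap L^3}$. For small $\lambda$, the Neumann series for $Du_\lambda=(I+\Gamma A)^{-1}Du^0$ converges in $L^2\cap L^{q'}$. This completes (b).

*Step 5: optimality.* Let $n^{1/3}X_n$ consist of the $n$ points of $\mathbb L=a\mathbb Z\times a\mathbb Z\times a^{-2}\mathbb Z$ closest to the origin. Then (A0) and (A1) hold with $\rho=1_{\mathcal O}$, where $\mathcal O$ is a ball. Pass to a subsequence as in (a).

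Take $S=\operatorname{diag}(-\frac13,-\frac13,\frac23)$. The formula for $\hat\Gamma$ gives $\Delta\mathcal K(y)S:S=\frac1{2\pi}\partial_3^4|y|^{-1}$. So on $\mathcal O$, $a_8S:S$ is a nonzero multiple of
$$\sum_{y\in\mathbb L\setminus\{0\}}\partial_3^4|y|^{-1}=48\zeta(5)a^{10}+O(a^{-2}),$$
where the main term comes from the vertical axis. Fix $a$ so large that this sum is nonzero.

Choose $u^0\in V\cap C_c^\infty$ with $Du^0=S$ on $\mathcal O$, and let $g=-\mu\Delta u^0$. By (7.3),
$$\lambda^{-8/3}\langle R_\lambda,u^0\rangle\to-2\mu\int_{\mathcal O}a_8S:S\ne0\qquad(\lambda\to0).\qquad∎$$

## 8. Random suspensions

### Proof of Corollary 3

At radius $1$, integrate $f_j\le(K_0\lambda)^j$ along the edges of a tree. The mean number per unit volume of tuples counted by $\mathsf n_{\mathcal T,s}$ is then at most $K_0\lambda\prod_e(\frac{4\pi}3K_0\lambda s_e^3)$.

A point with $N_x\ge j$ lies in a $4$-connected set of $j$ points. By Cayley's formula, such points have intensity at most
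$$\frac{j^{j-1}}{j!}K_0\lambda(CK_0\lambda)^{j-1}\le K_0\lambda(C'K_0\lambda)^{j-1}.$$
For small $K_0\lambda$, the ergodic theorem now gives (A0), (H1) and (H2).

It remains to compute $b_2$. By (2.4),
$$\delta E(\{0,y\})=-2(\tfrac{10\pi}3)^2\mathcal K(y)+\mathcal R(y),\qquad|\mathcal R(y)|\le C|y|^{-4}.$$
By the ergodic theorem, $\mathcal R$ contributes $\frac12\int\mathcal R(y)f_2(0,y)\,dy$ to $b_2$. This symmetric operator is rotation invariant, so it equals one fifth of its trace times the identity. As $\operatorname{tr}\mathcal K=0$, this is the integral term in the statement.

We show that $\mathcal K$ contributes nothing. Let $U\subset\mathcal O$ be a ball and $U_r=U/r$. Write $\mathcal K=(\mathcal K-\mathcal K_R)+\mathcal K_R$, where $\mathcal K_R$ is obtained by a smooth radial cutoff of the region $|y|\lesssim R$. The first part contributes zero by the ergodic theorem, because $f_2$ is radial.

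In $|U_r|^{-1}\sum_{x,y\in\mathcal P\cap U_r}\mathcal K_R(x-y)$, spread each point uniformly over a ball of radius $\sqrt R$. The error is $O(R^{-1/2})$, since $|\nabla\mathcal K_R(y)|\le C(R+|y|)^{-4}$. By ergodicity, the resulting density $\psi$ satisfies
$$\lim_{R\to\infty}\lim_{r\to0}|U_r|^{-1}\|\psi-f_11_{U_r}\|_{L^2}^2=0.$$
Convolution with $\mathcal K_R$ is bounded on $L^2$ uniformly in $R$. Finally, $\iint_{U_r\times U_r}\mathcal K_R(x-y)=0$, because $|U_r\cap(U_r+y)|$ is radial in $y$. So the second part also contributes zero, and Theorem 1(c) with $k=2$ concludes the proof. ∎

### Proof of Theorem 1(d)

We build groups of $k+1$ particles in which each of $k$ ranges of scales produces one logarithm. Constants depend only on $k$, and we first work at radius $1$.

Choose a spherical cap $\Sigma$ with $\mathsf H=\int_\Sigma\mathcal K\ne0$. Define $d_1,\dots,d_k$ by $d_{a+1}=d_a^{7k}$ and $d_k^2=\lambda^{-1/12}$. Put
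$$\mathcal D_a=\{y:\ y/|y|\in\Sigma,\ d_a\le|y|\le d_a^2\},\qquad I_a=\int_{\mathcal D_1\times\dots\times\mathcal D_a}\delta E(\{0,y_1,\dots,y_a\})\,dy,$$
and $I_0=\frac{10\pi}3I$. Integrating (2.4) gives
$$I_a=-\tfrac{10\pi}3(\log d_a)(I_{a-1}\mathsf H+\mathsf HI_{a-1})+o(1)\qquad(\lambda\to0).$$
Indeed, the error is $O(1/d_1)$ for $a=1$ and $O(d_{a-1}^{6a-4}/d_a)$ for $a\ge2$. Therefore
$$I_k=\tfrac{10\pi}3\big(-\tfrac{20\pi}3\big)^k\Big(\prod_a\log d_a\Big)\mathsf H^k+o(|\log\lambda|^k).$$
Since $\mathsf H$ is symmetric and nonzero, $|I_k|\ge c|\log\lambda|^k$.

Take a Poisson process of intensity $\lambda^{k+1}$ on $\mathbb R^3\times\mathcal D_1\times\dots\times\mathcal D_k$. To each of its points $(x,y)$ attach the group $x+\{0,y_1,\dots,y_k\}$, with root $x$. With $\ell=\lambda^{-1/3-k/4}$, the roots have intensity at most $C\ell^{-3}$. Keep a group only if no other root is within $2\ell$ of its root. This happens with a probability $p_0\ge c$ that does not depend on $y$. The resulting process $\mathcal P$ is stationary and ergodic, and its $\ell$-clusters are the groups.

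The density of $i$-tuples belonging to one group is at most $C\lambda^{k+1}\lambda^{-(k+1-i)/4}\le C\lambda^i$. The partition of a tuple of $\mathcal P$ into groups is determined by the positions of its points. The Mecke formula therefore gives $f_j\le(C\lambda)^j$ for all $j$.

Fill one half of a unit cube with a typical realization of $r\mathcal P$. Fill the other half with a cubic lattice whose spacing makes the total volume fraction tend to $\lambda$, leaving a gap $5r$ between the halves. For fixed $(\mathcal T,s)$, only $o(n)$ tuples meet both halves. As in the proof of Corollary 3, (A0), (H1) and (H2) hold with $K=K(k)$.

In the first half, apply (3.1) and (3.2) with $J=k+1$. The terms $m\ge2$ contribute $O(\ell^{-6})$ per unit volume, and the term $m=1$ is evaluated by the ergodic theorem. Thus $b,b_1,\dots,b_k$ are $O(\ell^{-3})$, and
$$A-\sum_{j\le k}A_j=b-\sum_{j\le k}b_j+O(\ell^{-6})=p_0\lambda^{k+1}I_k+O(\lambda^{2+3k/2}).$$
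This proves (d). ∎

## References

[BG] G. K. Batchelor, J. T. Green, The determination of the bulk stress in a suspension of spherical particles to order $c^2$, *J. Fluid Mech.* 56 (1972), 401–427.

[CM] M. Costabel, A. McIntosh, On Bogovskiĭ and regularized Poincaré integral operators for de Rham complexes on Lipschitz domains, *Math. Z.* 265 (2010).

[DG1] M. Duerinckx, A. Gloria, *On Einstein's effective viscosity formula*, Mem. Eur. Math. Soc. 7 (2023).

[DG2] M. Duerinckx, A. Gloria, Effective viscosity of semi-dilute suspensions, *Séminaire Laurent Schwartz* (2021–2022), Exposé III; arXiv:2301.00165.

[DG3] M. Duerinckx, A. Gloria, Continuum percolation in stochastic homogenization and the effective viscosity problem, arXiv:2108.09654.

[DG4] M. Duerinckx, A. Gloria, Analyticity of homogenized coefficients under Bernoulli perturbations and the Clausius–Mossotti formulas, *Arch. Ration. Mech. Anal.* 220 (2016), 297–361.

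[FFC] B. U. Felderhof, G. W. Ford, E. G. D. Cohen, Cluster expansion for the dielectric constant of a polarizable suspension, *J. Stat. Phys.* 28 (1982).

[G] D. Gérard-Varet, Derivation of the Batchelor–Green formula for random suspensions, *J. Math. Pures Appl.* 152 (2021); arXiv:2008.06324.

[GH] D. Gérard-Varet, M. Hillairet, Analysis of the viscosity of dilute suspensions beyond Einstein's formula, *Arch. Ration. Mech. Anal.* 238 (2020); arXiv:1905.08208.

[GM] D. Gérard-Varet, A. Mecherbet, On the correction to Einstein's formula for the effective viscosity, *Ann. Inst. H. Poincaré C* 39 (2022), 87–119.

[HV] R. M. Höfer, J. J. L. Velázquez, The method of reflections, homogenization and screening for Poisson and Stokes equations in perforated domains, *Arch. Ration. Mech. Anal.* 227 (2018).

[MT] F. Murat, L. Tartar, H-convergence, in *Topics in the Mathematical Modelling of Composite Materials*, Birkhäuser, 1997.

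[NK] K. C. Nunan, J. B. Keller, Effective viscosity of a periodic suspension, *J. Fluid Mech.* 142 (1984).

[P] J. Pertinand, A fixed point approach to Clausius–Mossotti formulas, communication at CANUM, June 2022.

[R] D. Ruelle, *Statistical Mechanics: Rigorous Results*, Benjamin, 1969.
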